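# Finiteness of variations of Hodge structure with given residual monodromy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be the function field of a complex curve, and let $N$ be large in terms of the rank and the weight. We prove that a Galois representation of $K$ modulo $N$ which is absolutely irreducible modulo a prime factor of $N$ lifts to only finitely many polarized variations of $\mathbb Z$-Hodge structure, up to deformation. No condition is put on the singular points or on the height. Over a base of any dimension, a variation is determined up to finite ambiguity by its monodromy modulo $N$ and one fiber.

## Contents

§0. Introduction

§1. The Hodge metric on a disc

§2. Flat vectors near a point

§3. The number of singular points

§4. Collisions of singular points

§5. Proofs of the main theorems

List of notation

References

## 0. Introduction

In this paper, we prove finiteness theorems for variations of Hodge structure whose locus of degeneration is not prescribed.

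Fix $r\ge1$ and $w\ge0$. A *VHS* means a polarized variation of $\mathbb Z$-Hodge structure of rank $r$ and weight $w$, with $h^{p,q}=0$ unless $p,q\ge0$.

Let $X$ be a connected smooth complex projective variety with function field $K$. A VHS *over $K$* is a VHS $V$ on some dense Zariski open set of $X$. Let $S(V)$ be the union of the prime divisors around which the monodromy is non-trivial. Then $V$ extends to $X\smallsetminus S(V)$.

For a free $\mathbb Z/N$-module $M$ of rank $r$ with a continuous action of $\mathrm{Gal}(\bar K/K)$, let $\mathcal H(M)$ be the set of isomorphism classes of VHS over $K$ such that $V_{\mathbb Z}/N\simeq M$. Proportional polarizations are identified.

**Theorem A.** *There is $N_0=N_0(r,w)$ with the following property. Let $N\ge N_0$, and assume that $M/\ell M$ is absolutely irreducible for some prime $\ell\mid N$.*

*(1) If $X$ is a curve, $\mathcal H(M)$ consists of finitely many deformation classes (5.1.1).*

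*(2) For $X$ of any dimension, the degree of $S(V)$ is bounded on $\mathcal H(M)$, and only finitely many monodromy groups occur, up to conjugacy in $\mathrm{GL}(r,\mathbb Z)$.*

**Theorem B.** *Let $N\ge N_0$, and let $M$ be arbitrary. For $b\in X$ and a polarized Hodge structure $H$, there are only finitely many $V\in\mathcal H(M)$ with $b\notin S(V)$ and $V_b\simeq H$.*

Note that $N_0$ does not depend on $K$.

Kato, Nakayama and Usui ([KU], [KNU]) attach nilpotent orbits to a period space $\Gamma\backslash D$, so that degenerating variations become horizontal maps to spaces $\Gamma\backslash D_\Sigma$. In general these spaces are neither compact nor algebraic. Theorem B shows that they nevertheless share a finiteness property of compact hyperbolic varieties.

**Corollary C.** *Let $D$ be a Griffiths period domain of rank $r$ and weight $w$. Let $\Gamma$ be a group of isometries of the lattice which is trivial modulo some $N\ge N_0$. For a pointed projective curve $(X,b)$ and $x\in\Gamma\backslash D$, there are only finitely many period maps $(X,b)\to(\Gamma\backslash D_\Sigma,x)$, all $\Sigma$ being taken together.*

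For a fixed singular locus, finiteness of monodromy is due to Faltings [F] in weight one and to Deligne [D] in general. The pointed form is in Javanpeykar–Litt [JL].

For abelian varieties with high level structure, Nadel [Na] and Noguchi [No] treated unrestricted singular loci by the hyperbolicity of a compactified moduli space. Brunebarbe [B] proved hyperbolicity results for the congruence covers of any one variety with a quasi-finite period map, the level depending on that variety. Bakker–Tsimerman [BT] proved the geometric Frey–Mazur conjecture for elliptic curves, the level depending on the gonality of $X$.

These works use a projective moduli space. In higher weight there is no such space, and $V$ may come from any of the period images in $\Gamma\backslash D$. Kato [K] points out the same difficulty for heights of motives.

Some lower bound on $N$ is needed, as the pullbacks of the Legendre family show. We do not prove that the height alone bounds $S(V)$ when $M$ is not fixed.

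In Section 1, we prove a sharp differential inequality for flat vectors, and show that a level structure prevents the energy from concentrating. In Sections 2 and 3, we bound the number of singular points in a disc. In Section 4, we show that the monodromy stays bounded when singular points collide. In Section 5, we use the openness theorem for nilpotent orbits in [KNU] to put a convergent sequence of variations into one family, and deduce the theorems.

## 1. The Hodge metric on a disc

### 1.1 Notation

**1.1.1.** Let $V$ be a VHS on a Riemann surface. By a *tensor space* $E$ we mean an exterior power of $V$ or of $\mathrm{End}\,V$. Sections 1.1 and 1.2 and the statements 2.1.1 and 2.1.2 apply also to exterior powers of these.

We index the Hodge decomposition by $j=p-q$. Thus
$$E_{\mathbb C}=\bigoplus E^j,\qquad \overline{E^j}=E^{-j},\qquad F^j=\bigoplus_{i\ge j}E^i .$$
The flat connection is $\nabla_h+\theta+\theta^*$, where $\nabla_h$ is unitary and preserves each $E^j$. Here $\theta=\vartheta\,dz$ and $\vartheta E^j\subset E^{j-2}$. The adjoint $\vartheta^*$ is also the complex conjugate of $\vartheta$.

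Unless we say "Euclidean", lengths and distances refer to the metric $|\vartheta||dz|$. Its area form is denoted by $\omega$. By the Schwarz lemma, this metric is at most a constant times the hyperbolic metric.

Constants with a numerical subscript depend only on $r$ and $w$. So do the constants $c,C>0$ until 1.4.2.

**1.1.2.** We scale the Hodge norm so that $V_{\mathbb Z}$ has covolume $1$. The *depth* at $x$ is
$$\delta(x)=\max\{\log^+(1/|v|_x)\mid 0\ne v\in V_{\mathbb Z}\}.$$
By reduction theory, a non-zero integral tensor has norm at least $ce^{-C\delta(x)}$. The function $\delta$ is $C$-Lipschitz, and so is $\log|a|$ for a flat tensor $a$.

**1.1.3.** We use the following results of Schmid [Sc] at a puncture $z=0$ with unipotent monodromy. Put $\tau=-\log|z|$.

(a) The $F^j$ extend to subbundles of the canonical extension, and the residue of the connection lies in $F^{-2}\mathrm{End}\,V$.

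(b) A holomorphic frame of $E/F^j$ is a frame of the canonical extension if and only if it and its dual frame have norms $\tau^{O(1)}$.

(c) Let $W$ be the monodromy filtration centered at $0$. An invariant flat vector of norm $O(\tau^{-k/2})$ lies in $W_{-k}$. Since the limit is a mixed Hodge structure, $W_{-k}\cap F_{\lim}^{-k+1}$ contains no non-zero real vector.

### 1.2 A subharmonic function attached to a flat vector

**1.2.1.** For $a=\sum a^j$ and $\Lambda>0$, put
$$|a|_\Lambda^2=\sum_j\Lambda^{-j}|a^j|^2 .$$
These are the metrics of the twistor family of Deligne and Simpson ([Si]).

For a non-zero real flat vector $a$, the function $\phi_\sigma=\log|a|_{e^\sigma}$ is even and convex in $\sigma$. Define
$$m(a)=\int_0^\infty\phi_\sigma\,\frac{d\sigma}{\cosh^2\sigma}.$$

**Lemma 1.2.2.** *(1) We have $|m(a)-\log|a||\le C$ and $|\nabla m(a)|\le C|\vartheta|$.*

*(2) The function $m=m(a)$ is subharmonic. For $\sigma_0>0$ and $\kappa=\partial_\sigma\phi_\sigma|_{\sigma_0}$,*
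$$|\nabla m|\le(\kappa\,\Delta m)^{1/2}+Ce^{-\sigma_0}|\vartheta| .$$
*In particular, $|\nabla m|^2\le C\Delta m$.*

*(3) If $a$ generates $\det A$ for a flat real subspace $A\subset V$ with orthogonal projector $\pi_A$, then $\Delta m(a)\ge c\,|[\vartheta,\pi_A]|^2$.*

*Proof.* Put $\rho=e^\sigma$, $\lambda=\rho+\rho^{-1}$, $b=\sum\rho^{-j/2}a^j$ and $g=|b|^2$. Flatness gives $\nabla_h'b=-\rho\theta b$ and $\nabla_h''b=-\rho^{-1}\theta^*b$. Hence
$$g_z=-\lambda\langle\vartheta b,b\rangle,\qquad g_{z\bar z}=\lambda(\rho|\vartheta b|^2+\rho^{-1}|\vartheta^*b|^2).$$
The first formula gives $|\nabla\phi_\sigma|\le Ce^\sigma|\vartheta|$ for $\sigma\ge0$. Together with $|\phi_\sigma-\phi_0|\le C\sigma$, this proves (1).

Normalize $|b|=1$ at the point considered. Let $\nu$ act on $E^j$ by $j/2$, so that $[\vartheta,\nu]=\vartheta$. Let $b_1,b_2,b_3$ be the components of $\vartheta b,\vartheta^*b,\nu b$ orthogonal to $b$. Then
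$$(\log g)_{z\bar z}=\lambda(\rho|b_1|^2+\rho^{-1}|b_2|^2),\qquad \partial_\sigma^2\phi_\sigma=2|b_3|^2,$$
$$\langle\vartheta b,b\rangle=\langle[\vartheta,\nu]b,b\rangle=\langle b_3,b_2\rangle-\langle b_1,b_3\rangle .$$
By Cauchy–Schwarz, $|\langle\vartheta b,b\rangle|^2\le|b_3|^2(\log g)_{z\bar z}$. That is,
$$|\nabla\phi_\sigma|^2\le\cosh^2\sigma\cdot\partial^2_\sigma\phi_\sigma\cdot\Delta\phi_\sigma .$$
Integrate the square root over $[0,\sigma_0]$ against $d\sigma/\cosh^2\sigma$, and apply Cauchy–Schwarz again. The range $\sigma\ge\sigma_0$ contributes $Ce^{-\sigma_0}|\vartheta|$. This proves (2).

Finally, $\vartheta b\wedge b$ is a Laurent polynomial in $\rho^{1/2}$ of bounded degree. Its value at $\rho=1$ is therefore bounded by a constant times its $L^2$-norm on $[1,2]$. This gives $\Delta m\ge c|(1-\pi_A)\vartheta\pi_A|^2$. Complex conjugation gives the same with $\vartheta^*$, and (3) follows. ∎

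### 1.3 Level structure and capacity

**1.3.1.** Let $\mathbb D$ be the unit disc. Until the end of Section 3, $V$ is a non-constant VHS on $\mathbb D\smallsetminus S$, where $S$ is finite and the monodromy around each point of $S$ is non-trivial. We assume that $V$ has *level $N$*, that is, its monodromy is trivial modulo $N$.

We often use the following observation. Integer matrices of operator norm $<1/r$ generate a nilpotent algebra. Indeed, every product of them has an integer trace of absolute value $<1$.

**Lemma 1.3.2.** *If $N$ is large in terms of $r$, $w$ and $L$, the monodromy group of every ball of radius $L$ is unipotent.*

*Proof.* The group is generated by loops of length $\le2L+1$. For such a loop $\gamma$, the integer matrix $(\gamma-1)/N$ has norm $\le Ce^{CL}/N$. ∎

Small loops around $s\in S$ have length tending to $0$. Hence the local monodromy at $s$ is unipotent, $\delta\to\infty$ at $s$, and $s$ is at infinite distance.

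**Proposition 1.3.3.** *If $N$ is large in terms of $r$ and $w$, then*
$$\int\varphi^2\omega\le C_0\int|\nabla\varphi|^2$$
*for every Lipschitz function $\varphi$ with compact support in $\mathbb D$.*

*Proof.* Points have capacity zero, so we may assume that the support avoids $S$.

Suppose first that the support lies in a ball with unipotent monodromy. Take a full flat flag there, with flat generators $a_i$ of the determinants. Since $\vartheta$ is nilpotent, its norm is bounded by a constant times that of its off-diagonal part. So 1.2.2 (3) gives $|\vartheta|^2\le C\sum\Delta m(a_i)$. For $m=m(a_i)$, we have by 1.2.2 (2)
$$\int\varphi^2\Delta m=-2\int\varphi\,\nabla\varphi\cdot\nabla m\le C\Big(\int|\nabla\varphi|^2\Big)^{1/2}\Big(\int\varphi^2\Delta m\Big)^{1/2}.$$
This proves the inequality in this case.

In general, add to our metric a small multiple of the hyperbolic metric of $\mathbb D\smallsetminus S$. Let $\omega'$ be the new area form. We obtain a planar geodesic space.

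By Jørgensen–Lang [JøL], who build on work of Fujiwara–Papasoglu, such a space has, for every $L>0$, a covering by sets $U_i$ of diameter $\le CL$ such that each ball of radius $L$ meets at most three of them. Here $C$ is universal.

Put $\chi_i=\max(0,1-\mathrm{dist}(\cdot,U_i)/L)$. Then $1\le\sum\chi_i^2\le3$. If $N$ is large in terms of $L$, the first case applies to each $\chi_i\varphi$. Summing over $i$,
$$\int\varphi^2\omega\le C\int|\nabla\varphi|^2+\frac C{L^2}\int\varphi^2\omega' .$$
Take $L^2=2C$ and let $\omega'\to\omega$. ∎

**1.3.4.** From now on $N$ is as in 1.3.3. Then $\{|z|\le0.95\}$ has area $\le C$.

By the length–area method, two continua in $\{|z|\le0.9\}\smallsetminus S$ of Euclidean diameter $\ge\varepsilon$ are joined by a path of length $\le C(\varepsilon)$. Indeed, the family of paths joining them has modulus bounded below.

### 1.4 Short circles

**1.4.1.** Fix a center $s$ with $|s|\le3/4$, and put $\tau=\tau_s=-\log|z-s|$. Derivatives and measures now refer to the flat cylinder with coordinates $(\tau,\arg(z-s))$. The letter $T$ always denotes a sufficiently large power of $2$. By 1.3.3,
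$$\int_{\tau\ge T}\omega\le C/T.\tag{1}$$

Let $\mathcal C$ be the union of the circles $\tau=\text{const}\ge2$ of length $\le1$. Let $d$ be the distance to $\mathcal C$. From (1) and Cauchy–Schwarz we get the following.

(a) The set $\{\tau\ge T,\ d>0\}$ has measure $\le C/T$.

(b) There is a circle $c_T$ of length $\le C/T$ on which $T\le\tau\le3T/2$.

(c) The circles $c_T$ and $c_{2T}$ are joined by a radial segment of length $\le C$. Hence $\mathcal C\cap\{T/2\le\tau\le4T\}$ has diameter $\le C_1$.

We fix points $x_T\in c_T$. Flat vectors are transported along these circles and segments.

**Lemma 1.4.2.** *Let $|z|\le2/3$, and let $e^{-t}$ be the Euclidean distance from $z$ to $S$. Then $t\le Ce^{C\delta(z)}$.*

*Proof.* We may assume that $t$ is large. Take the nearest point $s\in S$ as center, and take $T\in[t,2t)$. By the Schwarz lemma, the Euclidean disc of radius $e^{-t}/2$ around $z$ has diameter $\le C$. It meets $\mathcal C$ by (a). So $z$ is within distance $C$ of $c_T$.

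Since $s$ is at infinite distance, there is a point $y$ inside $c_T$ at distance $2$ from $c_T$. The unit ball around $y$ has area $\le C/T$. By the coarea formula, it contains a domain which contains the ball of radius $1/2$ and has boundary length $\le C/T$.

Suppose that all boundary curves of this planar domain have trivial monodromy. Then the period map lifts on it to a holomorphic curve in $D$. The local isoperimetric inequality for holomorphic curves shows that the ball of radius $1/2$ has area $\ge c$. This is impossible for large $T$.

Hence there is an integer matrix $\gamma\ne1$ with $|\gamma-1|_z\le C/T$. Now use 1.1.2. ∎

**1.4.3.** In the rest of Sections 1–3, we assume that $\delta\le d_0$ at some point of $\{|z|\le1/2\}$, and we take centers with $|s|\le1/2$. We fix a large number $R$, to be chosen in 3.2.1 in terms of $r$ and $w$. The constants $c,C$ may now depend on $d_0$ and $R$.

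By 1.4.2 and the Schwarz lemma, the depth is bounded on a Euclidean disc of radius $\ge c$. By 1.3.4 and 1.4.1 (c), for large $T$,
$$\delta(x_T)\le C_2\log T.$$

**1.4.4.** For $0\le i\le2r^2$, let $\Omega_T^i$ be the part of the closed annulus between $c_{T/2^{i+2}}$ and $c_{2^{i+2}T}$ where $d<R+i$. It contains $\{T/2\le\tau\le4T,\ d<R\}$.

Each of its points is joined to $x_T$ within it by a path of length at most $R$ plus a constant depending only on $r,w$. We choose $N_0$ so that 1.3.3 holds and 1.3.2 applies to balls of this radius. We assume $N\ge N_0$.

The monodromy group of $\Omega_T^i$ is then unipotent. By counting dimensions, there is an $i$ for which the groups of $\Omega^i_T$ and $\Omega_T^{i+2}$ have the same Zariski closure. Let $\mathfrak u_T\subset\mathrm{End}\,V_{\mathbb Q}$ be its Lie algebra at $x_T$. Put $\Omega_T=\Omega_T^{i+1}$ and $\Omega_T^+=\Omega_T^{i+2}$.

By the coarea formula, there is a domain between $\Omega^i_T$ and $\Omega_T$ with boundary length $\le C/T$. Its boundary curves generate its first homology. Join them to $x_T$ by paths of length $\le C$ in $\Omega_T$. For the resulting loops $\gamma$, we call $\xi=r!\log\gamma$ a *short element*.

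Short elements are integral, have norm $\le C/T$, and generate $\mathfrak u_T$.

## 2. Flat vectors near a point

### 2.1 Near constancy of the Hodge filtration

**Lemma 2.1.1.** *On $\{|z|\le2/3\}$, the canonical extension of $E/F^j$ has a holomorphic frame such that the frame and its dual have norms $\le C(2+t^+)^C$. Here $t$ is as in 1.4.2.*

*Proof.* Take a circle $|z|=r_0\in(3/4,7/8)$ avoiding $S$. By the Wiener–Masani factorization of positive matrix functions ([WM]), there is a holomorphic frame inside it which is unitary on it.

Let $p$ be the Green potential of $\omega$ in this disc. The curvature of $E/F^j$ is bounded by $C\omega$. So $\log|e|-Cp$ is subharmonic off $S$ for each vector $e$ of the frame or of its dual. Near $S$ it is at most $O(\log t)$ by 1.1.3 (b). Hence it is $\le0$ by the maximum principle.

The Euclidean disc of radius $e^{-u}$ around $z$ has area $\le C/u$ by 1.3.3. For $u\ge t+1$ it has area $\le Ce^{-2(u-t)}$ by the Schwarz lemma. Integrating in $u$ gives $p(z)\le C\log(2+t^+)$. ∎

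**Proposition 2.1.2.** *Let $a\in E_{\mathbb C}$ be killed by $\mathfrak u_T$. For $z,z'\in\Omega_T$ and $0\le\log\Lambda\le T^{1/2}$,*
$$|a\bmod F^j|_z\le T^C|a\bmod F^j|_{z'}+e^{-cT}|a|_{z'},\qquad |a|_{\Lambda,z}\le T^C|a|_{\Lambda,z'} .$$

*Proof.* Normalize $|a|_{z'}=1$. The vector $a$ is a single-valued flat section on $\Omega_T^+$. By 1.4.2, 1.4.3 and 2.1.1, its coordinates in the frame of $E/F^j$ are holomorphic functions bounded by $T^C$ there.

There is a compactly supported cutoff function $\chi$ on $\Omega_T^+$, equal to $1$ on $\Omega_T$, with Dirichlet energy $\le C/T$. Indeed, take a function of $d$ times a function of $\tau$, and use 1.4.1 (1).

Let $g$ be holomorphic on $\Omega_T^+$ with $|g|\le1$. The function $y\mapsto\max\{\chi(z)\mid g(z)=y\}$ has Dirichlet energy at most that of $\chi$. It equals $1$ on the connected set $g(\Omega_T)$ and vanishes outside the unit disc. A continuum of diameter $\varepsilon$ has capacity $\ge c/\log(C/\varepsilon)$ in the unit disc. So $g(\Omega_T)$ has diameter $\le Ce^{-cT}$.

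This proves the first inequality. The second follows because $|a|_\Lambda$ is comparable to $\max_j\Lambda^{-j/2}|a\bmod F^{j+1}|$. ∎

**Proposition 2.1.3.** *Let $P'\subset P$ be $\mathfrak u_T$-stable subspaces of $E$ with $\mathfrak u_T^{j+1}P\subset P'$. A product of $j$ short elements acts on $P/P'$ with norm $\le CT^{-j}$, and with $\Lambda$-norm $\le T^C\Lambda^j$ for $0\le\log\Lambda\le T^{1/2}$.*

*Proof.* The first bound is clear.

Put $P_i=\mathfrak u_T^iP+P'$. The local systems $P_i/P_{i+1}$ are trivial. The $\Lambda$-norm of $v\in P_i/P_{i+1}$ is $|v\wedge b|_\Lambda/|b|_\Lambda$, where $b$ generates $\det P_{i+1}$. By 2.1.2, it varies on $\Omega_T$ by a factor $\le T^C$.

Let $\tilde v(z)\in P_i/P_{i+2}$ be the $\Lambda$-orthogonal lifting of $v$. It is single-valued. The derivative of the metric $|\cdot|_\Lambda$ is bounded by $C\Lambda|\vartheta|$, by the proof of 1.2.2. So the flat derivative of $\tilde v$, which lies in $P_{i+1}/P_{i+2}$, has $\Lambda$-norm $\le C\Lambda|\vartheta||v|_\Lambda$.

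Integrate along a loop $\gamma$ of length $\le C$ in $\Omega_T$. We find that
$$\gamma-1:P_i/P_{i+1}\to P_{i+1}/P_{i+2}$$
has $\Lambda$-norm $\le T^C\Lambda$. A product of $j$ short elements is, up to a constant, the composite of $j$ such maps. ∎

### 2.2 Special pairs

**2.2.1.** Let $0<\alpha\le1/2$. Consider a pair $(a,k)$ of a non-zero $a\in E_{\mathbb Z}$ at $x_T$ and an integer $k\ge0$. We call it *$\alpha$-special at $T$* if
$$|a\bmod F^{-k}|\le\exp(-T^\alpha)\,|a| .$$
Its *score* is
$$f_T(a,k)=-m(a)(x_T)-\tfrac k2\log T .$$

From now on, constants may depend on $\alpha$, and $T$ is large in terms of $\alpha$. Put $\Lambda=\exp(T^{2\alpha/3})$.

(a) An $\alpha$-special pair satisfies $|a|_\Lambda\le2\Lambda^{k/2}|a|$.

(b) Fix $\eta>0$. If $|a|_\Lambda\le\Lambda^{(k+1)/2-\eta}|a|$, the pair is $(\alpha/2)$-special for large $T$.

(c) If $(a,k)$ is $\alpha$-special at $2T$ and $\mathfrak u_{2T}a=0$, it is $\alpha$-special at $T$.

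(d) We have $f_T(a,k)\le(C_3-k/2)\log T$. So $f_T\ge-\log T$ implies $k\le2C_3+2$ and $T^{-C}\le|a|\le T^C$.

Here (a) and (b) follow from the definitions, (c) from 2.1.2, and (d) from 1.1.2 and 1.4.3.

**2.2.2.** Define the *lateral energy*
$$\mathcal E(T',T'')=\int_{T'\le\tau\le T'',\ d\ge3}\tau\,\omega .$$
Each dyadic interval contributes at most a constant. We will show that the sum over all of them is bounded.

### 2.3 Two inequalities

**Proposition 2.3.1.** *Let $T'<T''$, and let $(a,k)$ be $\alpha$-special at $T''$. Assume that $\mathfrak u_Ta=0$ and $f_T(a,k)\ge-\log T$ for $T'<T\le T''$. Then $(a,k)$ is $\alpha$-special at $T'$, and*
$$f_{T'}\ \ge\ f_{T''}+\frac1{4\pi}\int_{2T'\le\tau\le T'',\ 0<d\le4}\tau\,\Delta m(a)\ -\ \frac{C_4}R\,\mathcal E(T',T'')-C .$$

*Proof.* The first assertion is 2.2.1 (c). The vector $a$ is a flat section on $\{T'\le\tau\le2T'',\ d<R\}$. There, put $m=m(a)$ and $f=-m-\frac k2\log\tau$. Then
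$$-\Delta(\tau f)=\tau\mathcal D,\qquad\mathcal D=\Delta m+\frac{2\,\partial_\tau m}\tau+\frac k{2\tau^2}.$$

We bound $\mathcal D$ from below. By 2.2.1 (a) and 2.1.2, we have $|a|_\Lambda\le T^C\Lambda^{k/2}|a|$ on $\Omega_T$. Take $\sigma_0=\log T$ in 1.2.2 (2). Convexity of $\phi_\sigma$ gives $\kappa\le k/2+T^{-\alpha/2}$. Completing the square in the two inequalities of 1.2.2 (2), we get
$$\mathcal D\ge-\frac{C(\tau^{-\alpha/2}+|\vartheta|)}{\tau^2},\qquad\mathcal D\ge\frac12\Delta m-\frac C{\tau^2}.$$
Use the first bound where $d=0$, and the second where $d>0$. After multiplication by $\tau$, the error terms have bounded total integral, by 1.4.1 (1) and (a).

Let $\chi$ be a function of $d$, equal to $1$ for $d\le R/2$ and to $0$ for $d\ge3R/4$, with $|\nabla\chi|\le4|\vartheta|/R$. Let $\beta(\tau)$ rise linearly from $0$ to $1$ on $[T',2T']$, equal $1$ on $[2T',T'']$, and fall linearly to $0$ on $[T'',2T'']$. Integration by parts gives
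$$\int\chi\beta\,\tau\mathcal D=\int\chi\beta'\,(f+\tau\partial_\tau f)+\int\beta\,\nabla\chi\cdot(\tau\nabla f+f\nabla\tau).$$

On $\Omega_T$ we have $|f-f_T|\le C$ and $|f|\le C\log T$. Also $\int|\nabla f|\le C$ on each dyadic interval. Hence, by 1.4.1 (a), the first integral on the right is $2\pi(f_{T'}-f_{T''})+O(1)$.

In the second integral, the term containing $\tau\nabla m$ is at most $(2\pi C_4/R)\,\mathcal E(T',T'')+C$ in absolute value. The other terms are $O(\log T/T)$ on each dyadic interval, by 1.4.1 (1) and (a). The assertion follows. ∎

**Proposition 2.3.2.** *Let $0=A_0\subset\dots\subset A_l=V_{\mathbb Q}$ satisfy $\mathfrak u_TA_i\subset A_{i-1}$, and let $a_i$ generate $\det A_i$. With integrals taken between $c_T$ and $c_{2T}$,*
$$\int_{d\ge3}\omega\ \le\ C_5\sum_i\int_{0<d\le4}\Delta m(a_i)+CT^{-3/2}.$$

*Proof.* Apply 1.3.3 to $\min(1,\max(0,d-2))$, extended by zero beyond the two circles. This reduces us to bounding $\int\psi^2\omega$, where $\psi$ is a fixed function of $d$, supported in $[1,4]$ and equal to $1$ on $[2,3]$.

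On $\Omega_T$, identify $V_{\mathbb R}$ with the trivial bundle $\bigoplus A_i/A_{i-1}$ by orthogonal splitting. The Hodge metric and the operator $\nu$ of 1.2.2 become single-valued matrix functions $h$ and $\nu$. In a basis orthonormal at $x_T$, the functions $h^{\pm1}$ and $\nu$ are bounded, with gradients $\le C|\vartheta|$.

The diagonal blocks of $\Theta=\theta+\theta^*$ are $-\frac12h^{-1}dh$. Let $\vartheta^{\rm off}$ be the off-diagonal part of $\vartheta$. By 1.2.2 (3), $|\vartheta^{\rm off}|^2$ is bounded by a multiple of $\sum\Delta m(a_i)$.

Since $\mathrm{tr}(\nu[\vartheta,\vartheta^*])=-|\vartheta|^2$, the form $\omega$ is a constant multiple of $\mathrm{tr}(\nu\,\Theta\wedge\Theta)$. Therefore
$$\omega=\sum g_{pq}\,dh_p\wedge dh_q+O(|\vartheta||\vartheta^{\rm off}|).$$
Here the $h_p$ are the entries of $h$, the $g_{pq}$ are fixed smooth functions of $(h,\nu)$, and the implied constant depends only on $r,w$.

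We use Wente's inequality
$$\Big|\int\varphi\,du\wedge dv\Big|\le C\|\nabla\varphi\|_2\|\nabla u\|_2\|\nabla v\|_2$$
for compactly supported $\varphi$. Its constant does not depend on the domain ([T], [G]). With $\varphi=\psi^2g_{pq}$, the first sum contributes $O(T^{-3/2})$ to $\int\psi^2\omega$. Cauchy–Schwarz on the remaining term finishes the proof. ∎

## 3. The number of singular points

### 3.1 Modifications of special pairs

A *marked flag* is a flag of rational subspaces $A$ of $V$, together with special pairs $(a_A,k_A)$, where $a_A$ generates $\det(A\cap V_{\mathbb Z})$. The subspaces $0$ and $V_{\mathbb Q}$ are marked with $k=0$ and have score $0$.

The use of flags of sublattices of small covolume is modeled on Margulis's non-divergence argument [M].

**Lemma 3.1.1.** *In each statement, the given pairs are $\alpha$-special at $T$ with scores $\ge-\log T$, and the new pairs are $(\alpha/2)$-special at $T$.*

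*(1) If $\mathfrak u_Ta\ne0$, there is $(a',k')$ with $\mathfrak u_Ta'=0$, $k'\ge k+2$ and $f_T(a',k')\ge f_T(a,k)-C$.*

*(2) A marked flag which is not $\mathfrak u_T$-stable can be replaced by a stable one with the same dimensions. No $k_A$ decreases, some $k_A$ increases by at least $2$, and each score decreases by at most $C$.*

*(3) Let $A\subset A'$ be consecutive stable members of a marked flag, with $\mathfrak u_T$ acting non-trivially on $A'/A$. Then one can insert a member strictly between them whose score is at least the smaller of their scores minus $C$.*

*Proof.* (1) Let $j$ be maximal with $\mathfrak u_T^ja\ne0$. Apply to $a$ a product of $j$ short elements which does not kill it, and call the result $a'$. By 2.1.3 for the submodule generated by $a$,
$$|a'|\le CT^{-j}|a|,\qquad|a'|_\Lambda\le T^C\Lambda^j|a|_\Lambda .$$
Take $k'=k+2j$. Since $|a'|\ge T^{-C}$, the assertion follows from 2.2.1 (a), (b) and (d).

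(2) Let $j_A$ be the integer $j$ for $a_A$. Take a sequence $\xi_1,\dots,\xi_q$ of bounded length in a bounded generating set of short elements, such that every word of length $\le\max j_A$ in this set occurs as a subsequence. Put
$$g(u)=\prod_i\exp(un_i\xi_i).$$

The polynomial $g(u)a_A$ has degree $\le j_A$ in $u$. Its coefficient of $u^{j_A}$ is a non-zero polynomial in the $n_i$. Choose bounded integers $n_i$ for which all these coefficients are non-zero.

They are killed by $\mathfrak u_T$, and they generate the determinants of the subspaces $\lim_{u\to\infty}g(u)A$. These subspaces form a stable flag. The coefficients have bounded denominators and satisfy the estimates in (1). Mark the new subspaces with $k_A+2j_A$.

(3) Let $j\ge1$ be maximal such that a product $\xi$ of $j$ short elements is non-zero on $A'/A$. Let $e$ be its rank. Let $B$ and $B'$ be the inverse images in $A'$ of its kernel and its image. Since $\xi$ is nilpotent, both lie strictly between $A$ and $A'$.

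The determinant of $\xi:A'/B\to B'/A$ is a non-zero integer. So 2.1.3 gives
$$|a_B||a_{B'}|\le CT^{-je}|a_A||a_{A'}|,\qquad|a_B|_\Lambda|a_{B'}|_\Lambda\le T^C\Lambda^{je}|a_A|_\Lambda|a_{A'}|_\Lambda .$$
Define
$$k_B=\Big\lfloor\frac{2\log(|a_B|_\Lambda/|a_B|)}{\log\Lambda}+\frac14\Big\rfloor ,$$
and similarly $k_{B'}$. Both pairs are $(\alpha/2)$-special by 2.2.1 (b).

The second inequality gives $k_B+k_{B'}\le k_A+k_{A'}+2je$. By the first, the sum of the two new scores is at least the sum of the two old scores minus $C$. Insert whichever of $B,B'$ has the larger score. ∎

### 3.2 Boundedness of the lateral energy

**Proposition 3.2.1.** *If $R$ is large in terms of $r$ and $w$, there are $T_0$ and $C$, depending only on $r,w,d_0$, such that $\mathcal E(T_0,\infty)\le C$.*

*Proof.* Let $T''\ge T_0$. We run through $T=T'',T''/2,\dots,T_0$, carrying a marked flag. We start with the flag $0\subset V_{\mathbb Q}$. At each $T$, we apply 3.1.1 (2) and (3) until $\mathfrak u_T$ preserves the flag and kills its graded pieces. Then we transport the flag to $x_{T/2}$.

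As long as all scores are $\ge-\log T_0$, the integers $k_A$ are bounded by 2.2.1 (d). So the total number of modifications in the whole process is bounded by a number $n_0=n_0(r,w)$. All pairs are then $\alpha$-special with $\alpha=2^{-n_0-1}$.

By 2.3.1 and 3.1.1, every score is at least
$$-C-\frac{C_4}R\,\mathcal E(T_0,T'').\tag{1}$$

On an interval without modification, sum 2.3.1 over the flag and apply 2.3.2. The sum of the scores increases by at least $(c_1-rC_4/R)$ times the lateral energy of the interval, minus $C$. Here $c_1>0$ depends only on $r,w$.

At most $r$ members are inserted, and their scores satisfy (1). Using 2.2.1 (d) at $T_0$, we obtain
$$\Big(c_1-\frac{2rC_4}R\Big)\mathcal E(T_0,T'')\le rC_3\log T_0+C.\tag{2}$$
The constants $C$ in (1) and (2) are independent of $T_0$ and $T''$.

Put $C_6=4rC_3/c_1$. Choose
$$R\ge\max(4rC_4/c_1,\ 2C_4C_6,\ 2C_1+30).$$
Then choose $T_0$ large. Suppose that $\mathcal E(T_0,\infty)>C_6\log T_0$. Take the least $T''$ with $\mathcal E(T_0,T'')\ge C_6\log T_0$. Then $\mathcal E(T_0,T'')\le C_6\log T_0+C$.

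Now (1) is at least $-C-\frac12\log T_0$. So, by induction along the process, the assumption on the scores holds throughout. Then (2) gives $2rC_3\log T_0\le rC_3\log T_0+C$. This is false for large $T_0$. ∎

This fixes $R$, and hence $N_0$.

**Corollary 3.2.2.** *Given $\alpha$ and $C'$, there are $T_1$ and $C''$ with the following property. Let $(a,k)$ be $\alpha$-special at $T''\ge T_1$ with score $\ge-C'$. Transport it down to $T_1$, applying 3.1.1 (1) whenever $\mathfrak u_T$ does not kill it. Then at most $n_0$ modifications occur, and all scores, including the initial one, lie in $[-C'',C'']$.*

*Proof.* By 2.3.1, 3.1.1 and 3.2.1, the score loses only a bounded amount from any stage of the process to any later stage. So it stays $\ge-\log T_1$ if $T_1$ is large. Its final value is at most $C_3\log T_1$. ∎

### 3.3 The bound

**Theorem 3.3.1.** *Let $N\ge N_0$. The number of points of $S$ in $\{|z|\le1/2\}$ is bounded in terms of $r$, $w$ and $d_0$.*

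*Proof.* We consider only points of $S$ in this disc.

**Claim 1.** *There is a constant $L$ such that, for each center $s\in S$ and each $T\ge T_1$, two of the circles $c_{T'}$ with $T\le T'\le LT$ are at distance $>C_1+12$.*

Let $\gamma_s$ be the local monodromy. By 1.1.3 (a) and 1.4.1 (b), the pair $(r!\log\gamma_s,2)$ is $\frac12$-special with score $\ge-C$ at all sufficiently large $T''$. Apply 3.2.2.

If $L$ is large, $[T,LT]$ contains an interval without modification whose ends have a large ratio. The scores are bounded and $k\ge2$. So $m(a)$ differs by a large amount at the two ends.

A path of length $\le C_1+12$ between the two end circles would have a subpath joining them in the region $d<R$ on which $a$ is flat. This contradicts 1.2.2 (1).

**Claim 2.** *For each $s\in S$, the numbers $\tau_s(s')$ ($s'\in S$, $s'\ne s$) meet a bounded number of intervals $[T,2T)$.*

Let $\tau_s(s')\in[T,2T)$ with $T$ large. Apply Claim 1 with center $s'$ at $4T$. We get two circles around $s'$, of Euclidean radii $\ge e^{-6LT}$, on which $|\tau_s-\tau_s(s')|\le1$.

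Let $d$ be the distance function for the center $s$. By 1.4.1 (c), one of the two circles lies in $\{d>5\}$.

The function $\min(1,\max(0,d-3))$ equals $1$ on this circle. It vanishes on the nearest circles of $\mathcal C$ on both sides. By the capacity bound for a continuum, its Dirichlet energy between them is $\ge c/(LT)$. Thus $\mathcal E(T/2,4T)\ge c/L$. Claim 2 follows from 3.2.1.

**Claim 3.** *A subset of $S$ of Euclidean diameter $\le e^{-T}$ is covered by a bounded number of Euclidean discs of radius $e^{-8T}$.*

Take a maximal $e^{-8T}$-separated subset. Around each of its points, Claim 1 at $16T$ gives an annulus of modulus $\le CLT$ whose boundary circles are at distance $\ge1$. Each such annulus has area $\ge c/(LT)$. They are disjoint, and their total area is $\le C/T$. This proves Claim 3.

Now let $S'\subset S$ have Euclidean diameter in $(e^{-2T},e^{-T}]$. Divide it into boundedly many pieces by Claim 3. For each $s\in S'$, there is $s'\in S'$ with $\tau_s(s')<3T$. On the other hand, $\tau_s\ge4T$ on the piece containing $s$.

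So passing from $S'$ to a piece lowers, for every point, the number of intervals counted in Claim 2. After boundedly many steps all pieces are points. ∎

## 4. Collisions of singular points

In this section, $V_\nu$ ($\nu=1,2,\dots$) is a sequence of VHS of level $N\ge N_0$ on $\mathbb D\smallsetminus S_\nu$. We assume that the sets $S_\nu$ have the same number of elements and tend to $\{0\}$. We label their elements.

We also assume that $V_\nu$ converges on $\mathbb D\smallsetminus\{0\}$ to a VHS $V_\infty$. This means that the polarized lattices at a base point are identified and the period maps converge locally uniformly. In particular, Sections 1–3 apply with a fixed $d_0$.

We pass to subsequences freely. Constants may depend on the sequence but not on $\nu$.

### 4.1 The monodromy algebra

**Proposition 4.1.1.** *Let $J\subset\mathrm{End}\,V_{\mathbb Q}$ be the algebra without unit generated by the $\gamma-1$, for $\gamma$ in the monodromy group of $V_\nu$. After passing to a subsequence:*

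*(1) $J$ is nilpotent. The algebra $J$ and the classes of $\gamma_s-1$ in $J/J^2$ ($s\in S_\nu$) are independent of $\nu$.*

*(2) $J^2_{\mathbb C}\cap F^{-2}_{\lim}=0$, where $F_{\lim}$ is the limit filtration of $\mathrm{End}\,V_\infty$.*

*Proof.* We may assume that the ratios of the numbers $\tau_s(s')$ converge in $[0,\infty]$. These numbers then fall into orders of magnitude $1\ll t_1\ll\dots\ll t_q$.

For $0\le l\le q$, an *$l$-cluster* is a class for the equivalence relation $\tau_s(s')\gg t_l$, where $t_0=1$. So the $q$-clusters are points, and $S_\nu$ is the only $0$-cluster.

Let $I_l=[Lt_l,t_{l+1}/L]$, where $L$ is a large constant and $t_{q+1}=\infty$. Take a center in an $l$-cluster and $T\in I_l$. Then $c_T$ encloses exactly this cluster, and $\Omega_T^+$ lies in an annulus without singular points.

Define $J$ for the disc inside $c_T$ as in the statement. If it is nilpotent, let $b$ generate $\det(J^2\cap\mathrm{End}\,V_{\mathbb Z})$, and put
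$$k=\sum_{i\ge2}2i\dim J^i/J^{i+1},\qquad b_s=b\wedge(\gamma_s-1).$$
These vectors are invariant under the monodromy of the disc. We prove the following by downward induction on $l$.

$(*)$ *For $T\in I_l$, $J$ is nilpotent. The pair $(b,k)$, and the pairs $(b_s,k+2)$ with $b_s\ne0$, are $\alpha$-special with bounded scores, for some $\alpha>0$.*

By 3.2.2, it suffices to prove nilpotence, specialness and a lower bound for the scores at the upper end of $I_l$. For this it suffices to show, at that end, for a small fixed $\eta>0$:

(i) $J$ is generated by integer matrices of norm $\le C/T$, congruent to the $\gamma_s-1$ modulo $J^2$.

(ii) The class of $\gamma_s-1$ in $J/J^2$ has $\Lambda$-norm $\le T^C\Lambda^{1+\eta}$, for some $\Lambda$ with $\log\Lambda$ comparable to a small positive power of $T$.

Indeed, (i) implies nilpotence by 1.3.1. Products of generators span $J^i/J^{i+1}$, and both norms are submultiplicative. Hence
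$$|b|\le CT^{-k/2},\qquad|b|_\Lambda\le T^C\Lambda^{(1+\eta)k/2},$$
and likewise for $b_s$ with $k+2$. Now use 2.2.1 (b).

For $l=q$, statements (i) and (ii) hold for all sufficiently large $T$ by 1.1.3.

Assume $(*)$ for $l$, and let $T$ be the lower end of $I_l$. We first verify (i) and (ii) for each $l$-cluster at this $T$.

The scores of $b$ and $b_s$ are bounded. So $\gamma_s-1$ has norm $|b_s|/|b|\le C/T$ in $J/J^2$. Hence $J^i/J^{i+1}$ is spanned by integral classes of norm $\le CT^{-i}$. It follows that the lattice in $J^2$ has covering radius $\le CT^{-2}$. This gives (i).

Next, $|b|_\Lambda\ge\Lambda^{k/2-\eta}|b|$. Otherwise $(b,k-1)$ would be special by 2.2.1 (b), with score $\ge\frac12\log T-C$, contrary to 3.2.2. Together with 2.2.1 (a) for $b_s$, this gives (ii).

Now consider the $l$-clusters inside one $(l-1)$-cluster. Let $T'$ be the upper end of $I_{l-1}$. The ratio $T/T'$ is bounded.

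From the centers of the small clusters, draw parallel Euclidean half-lines. For most directions, each avoids the other small discs. By 1.4.1 (1), we can also arrange that each has length $\le C$ between its own circle $c_T$ and the outer circle $c_{T'}$.

The fundamental groups of the small punctured discs, attached by these arcs, generate that of the large one. So (i) holds for the large cluster at $T'$, and its algebra $J$ is nilpotent.

At each $x_T$, the bound (ii) for the small algebra implies the same bound in the quotient $J/J^2$ of the large algebra. This quotient is a trivial local system on the large disc. Boundedly many applications of 2.1.2 carry the bound to $x_{T'}$. This proves $(*)$.

Take $l=0$ and a fixed $T$. The integral vectors $b,b_s$ are bounded, and so are the generators in (i), which we derived from $(*)$. This proves (1).

Let $\nu\to\infty$ in $(*)$, for each fixed large $T$. For $V_\infty$ we get, by 1.1.3,
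$$b\in W_{-k}\cap F_{\lim}^{-k},\qquad b_s\in F_{\lim}^{-k-2},\qquad b\notin F_{\lim}^{-k+1}.$$
So the jumps of $F_{\lim}$ on $J^2$, counted with multiplicity, add up to $-k$. Also $\gamma_s-1\in F_{\lim}^{-2}+J^2_{\mathbb C}$.

Taking products, all jumps on $J^i/J^{i+1}$ are $\ge-2i$. By the definition of $k$, they are all equal to $-2i$ for $i\ge2$. This proves (2). ∎

### 4.2 The residues

We fix a basis of $V_{\mathbb Z}$ in which $J$ is strictly upper triangular. Let $U$ be the group of upper unitriangular matrices.

**Proposition 4.2.1.** *After passing to a subsequence and shrinking the disc, the canonical extension of $V_\nu$ has a frame with the following properties.*

*(1) The connection is $d+\sum_{s\in S_\nu}B_s\,dz/(z-s)$, with constant strictly upper triangular $B_s$ which converge as $\nu\to\infty$.*

*(2) The Hodge filtration converges uniformly on the disc.*

*(3) The chosen basis of $V_{\mathbb Z}$ is the fundamental solution $(1+O(1/z))z^{-\sum B_s}$.*

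*Proof.* Take the frames of 2.1.1 for all the bundles in question. By Montel's theorem they converge on the punctured disc. By 1.1.3 (b), the limits are frames of the canonical extensions for $V_\infty$.

In these frames, holomorphic sections and maps which converge on a circle converge inside it, by the maximum principle. Apply this to the maps $E\to E/F^j$ and to invariant flat tensors. By 4.1.1 (1), the following objects converge uniformly near $0$ to those of $V_\infty$:

- the filtration $F$;
- the flat subbundles $J$, $J^2$ and $J^iV$;
- the flat sections of $J/J^2$ and of $J^iV/J^{i+1}V$.

The residue at $s$ lies in $J\cap F^{-2}$. Its class in $J/J^2$ is that of $-(\gamma_s-1)/2\pi i$, which is bounded. By 4.1.1 (2), the residue is bounded.

Choose convergent frames adapted to the flag $J^iV$ which induce flat bases of its graded pieces. The connection matrix is then strictly upper triangular, with bounded residues. It is bounded on a circle, so its holomorphic part is bounded.

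Remove the holomorphic part by gauge transformations, one superdiagonal at a time. Each step is an integration and preserves boundedness on a smaller disc. Finally, conjugate by a bounded constant element of $U(\mathbb C)$ to get (3). ∎

### 4.3 The monodromy

**4.3.1.** If $0\notin S_\nu$, we add it, with trivial monodromy. Write $S_\nu=\{s_1=0,s_2,\dots,s_n\}$. We may assume that $(\mathbb P^1;\infty,1,s_1,\dots,s_n)$ converges in $\overline M_{0,n+2}$.

Let $\mathcal N$ be the set of nodes of the limit. Each $e\in\mathcal N$ separates a subset of the $s_i$, which we also call $e$, from $\infty$ and $1$. Take local coordinates $(t,u)$ at the limit, where $t=(t_e)$ are the parameters of the nodes.

A choice of $z_e=(2\pi i)^{-1}\log t_e$ determines by continuity a system of generators of the fundamental group. We arrange that each $e$ is an interval of indices. The monodromy is then a tuple $\gamma=(\gamma_1,\dots,\gamma_n)\in U(\mathbb C)^n$.

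Changing $z_e$ by $1$ is a Dehn twist. It conjugates the $\gamma_i$ with $i\in e$ by $(\prod_{i\in e}\gamma_i)^{\pm1}$. Since $U$ is unipotent, this action of $\mathbb Z^{\mathcal N}$ extends to an algebraic action of $\mathbb C^{\mathcal N}$ on $U(\mathbb C)^n$, defined over $\mathbb Q$.

Let $\mathrm{Mon}(B,z,u)$ be the monodromy of the system 4.2.1 (1), normalized as in 4.2.1 (3). Then
$$\Phi(B,t,u)=(-z)\cdot\mathrm{Mon}(B,z,u)$$
is single-valued and holomorphic where $\prod t_e\ne0$.

For bounded $\mathrm{Re}\,z$, the entries of $\mathrm{Mon}$ are iterated integrals of length $<r$ of the forms $d\log(\,\cdot-s_i)$. The paths can be chosen so that the absolute values of these forms have integrals $O(1+\sum|\log|t_e||)$. So $\Phi$ grows at most like a power of $\sum|\log|t_e||$. Hence it extends holomorphically across $\prod t_e=0$.

**Proposition 4.3.2.** *Choose $z_\nu$ for $V_\nu$ with bounded real part. After passing to a subsequence, the monodromy tuple $\gamma$ of $V_\nu$ is independent of $\nu$. If $\mathfrak l\subset\mathbb C^{\mathcal N}$ is its stabilizer, $z_\nu$ is at bounded distance from $\mathfrak l$.*

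The use of integrality here follows an idea of Cattani–Deligne–Kaplan [CDK].

*Proof.* Let $\gamma_\nu$ be the tuple, and put $y_\nu=-\mathrm{Im}\,z_\nu$. By 4.2.1 and 4.3.1, the tuple $(iy_\nu)\cdot\gamma_\nu$ is bounded.

Let $U_j\subset U$ be the subgroup in which the first $j-1$ superdiagonals vanish. Suppose that $\gamma_\nu\bmod U_j$ is constant, as is the case for $j=1$. Its stabilizer $\mathfrak l_j$ is a linear subspace defined over $\mathbb Q$.

Orbits of unipotent groups on affine varieties are closed. So the orbit map is a closed embedding of $\mathbb C^{\mathcal N}/\mathfrak l_j$. Hence $y_\nu$ is at bounded distance from some real $y'_\nu\in\mathfrak l_j$, and $(iy'_\nu)\cdot\gamma_\nu$ is bounded.

Since $U_j/U_{j+1}$ is central in $U/U_{j+1}$, an element $y\in\mathfrak l_j$ changes the $j$-th superdiagonal of $\gamma_\nu$ by a linear function of $y$ with rational coefficients.

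So the $j$-th superdiagonal of $\gamma_\nu$ is the real part of that of $(iy'_\nu)\cdot\gamma_\nu$. It is bounded and integral, hence constant on a subsequence. We conclude by induction on $j$. ∎

**4.3.3.** Write $z_\nu\in\zeta_\nu+\mathfrak l$ with $\zeta_\nu$ convergent. Let $\mathcal P$ be the set of $(B,t,u,\zeta)$ near the limit such that
$$\Phi(B,t,u)=(-\zeta)\cdot\gamma,\qquad t\,e^{-2\pi i\zeta}\in\overline{\exp(2\pi i\,\mathfrak l)} .$$
Since $\exp(2\pi i\,\mathfrak l)$ is an algebraic subtorus, $\mathcal P$ is an analytic set. The $V_\nu$ give a convergent sequence in $\mathcal P$.

At a point of $\mathcal P$ with $\prod t_e\ne0$, we can choose $z\in\zeta+\mathfrak l$. The monodromy is then $z\cdot\Phi=\gamma$. So this part of $\mathcal P$ parametrizes an isomonodromic family with integral monodromy.

## 5. Proofs of the main theorems

### 5.1 Families

**5.1.1.** In Sections 5.1 and 5.2, $X$ is a curve.

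A *family* over a connected reduced analytic space $Z$ consists of a subspace of $X\times Z$, finite étale over $Z$, and the following data on its complement: a $\mathbb Z$-local system, a flat bilinear form and a holomorphic filtration. These data must define a VHS on each fiber. *Deformation equivalence* is the equivalence relation generated by families.

**5.1.2.** Let $G$ be the image of the Galois group in $\mathrm{Aut}\,M$, and let $X'\to X$ be the corresponding Galois cover. For $V\in\mathcal H(M)$, the pullback $V'$ to $X'$ has level $N$.

Fix finitely many coordinate discs whose open half discs cover $X'$. Call a path in $X'$ *good* if its length is bounded above and its diameter in a fixed metric is bounded below, uniformly in $V$.

By 1.3.3, each half disc contains a good path. By 1.3.4, any two good paths are at bounded distance.

**Lemma 5.1.3.** *Consider the variations $V$ in Theorem A, or those in Theorem B. The depth is uniformly bounded on good paths. Consequently $\#S(V)$ is bounded.*

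*Proof.* In Theorem B, the depth at a point over $b$ is fixed. By 1.4.2 and the Schwarz lemma, this point lies on a good path.

In Theorem A, take a point $x'$ on a good path, unramified over $X$. The $G$-translates of this path are good. So $x'$ is joined to each $gx'$ by a path of bounded length.

Project these paths to $X$. We get monodromy elements $\gamma_g$ of bounded Hodge norm whose reductions modulo $N$ exhaust $G$.

If $\delta(x')$ is large, two consecutive successive minima $\lambda_i,\lambda_{i+1}$ of $V_{\mathbb Z}$ have a ratio larger than all $|\gamma_g|$. The rational span of the integral vectors of norm $\le\lambda_i$ is then stable under every $\gamma_g$. Its intersection with $V_{\mathbb Z}$ reduces to a proper non-zero $G$-submodule of $M/\ell M$. This is a contradiction.

The last assertion follows from 3.3.1. ∎

**Proposition 5.1.4.** *Let $V_\nu$ be a sequence of variations as in 5.1.3. After passing to a subsequence, there are an irreducible analytic space $Z$, a point $p_\infty\in Z$, and a family in $\mathcal H(M)$ over a dense Zariski open set $Z^\circ\subset Z$, such that $V_\nu$ is the member at a point $p_\nu$ and $p_\nu\to p_\infty$.*

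*In the case of Theorem B, all members have fiber $H$ at $b$, and their period maps near $b$ extend holomorphically in the parameter to $Z$.*

*Proof.* *Step 1: convergence.* By 5.1.3, we may assume that the sets $S(V'_\nu)$ have constant cardinality and converge.

Take a $G$-stable collection of small disjoint discs, centered at the limit points and at the ramification points. We take coordinates in which the stabilizers act by rotations. Let $Y$ be the complement in $X'$ of smaller concentric discs. In the case of Theorem B, 1.4.2 allows us to assume that $Y$ contains the points over $b$.

At a base point in $Y$ the depth is bounded. By Mahler's criterion, we can choose bases of $V_{\nu,\mathbb Z}$ in which the Hodge metrics converge. In the case of Theorem B, we use isomorphisms $V_{\nu,b}\simeq H$.

By the Schwarz lemma, the monodromy on $Y/G$ is bounded on fixed generators. So it is constant on a subsequence.

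We may take the polarization to be constant. In Theorem B this is given. In Theorem A, the monodromy on $Y/G$ is absolutely irreducible, so an invariant form is unique up to a scalar.

By the Schwarz lemma again, the period maps converge away from the centers. So Section 4 applies to each disc.

*Step 2: the parameter space.* Let $\mathcal P$ be the product, over the discs, of the spaces 4.3.3. Glue the fixed flat bundle on $Y$ to the Fuchsian systems on the discs by the solutions 4.2.1 (3). These solutions are holomorphic in the parameters on the gluing annuli, even where poles collide. So we get a holomorphic vector bundle on $X'\times\mathcal P$.

In the relative Douady space of its filtrations by subbundles, impose the following closed analytic conditions.

- On $Y$, the filtration is $G$-invariant and satisfies Griffiths transversality and the first bilinear relation.
- The group $G$ permutes the labeled poles as it does for the $V'_\nu$.
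- In the case of Theorem B, the fiber at $b$ is $H$.

By 4.2.1 (2), the $V_\nu$ give points $p_\nu$ of this space which converge to a point $p_\infty$. Let $Z$ be a local irreducible component at $p_\infty$ containing infinitely many $p_\nu$. Shrink it so that the filtration at the base point always lies in $D$.

Let $Z^\circ$ be the part where the poles are distinct. It is connected. Over $Z^\circ$ we have an isomonodromic family of integral local systems with a flat bilinear form. Transversality and the first bilinear relation hold on all of $X'$ by analytic continuation.

The action of $G$ on the local system over $Y$ extends over the punctured discs at the points $p_\nu$. The family is topologically locally trivial, so the action extends at every point of $Z^\circ$. Thus the family descends to $X$, and its reduction modulo $N$ is $M$.

*Step 3: positivity.* Let $Z^+\subset Z^\circ$ be the set of points at which the filtration lies in $D$ everywhere. It contains the $p_\nu$.

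The set $Z^+$ is closed in $Z^\circ$. Indeed, period maps to the complete space $D$ are equicontinuous, and their values at the base point converge in $D$.

We show that $Z^+$ is open. Away from the poles, this holds because $D$ is open in its compact dual.

At a pole with monodromy cone $\sigma$, the untwisted filtration defines a holomorphic map from a neighborhood in $X'\times Z^\circ$ to the space $\check E_\sigma$ of [KNU] Section 4.2. By transversality, its image lies in $\tilde E_\sigma$.

By [KNU] Theorem 4.5.6, the subset $E_\sigma$ of points giving Hodge structures or nilpotent orbits is open in $\tilde E_\sigma$ for the strong topology. So its inverse image under our holomorphic map is open. Over a point of $Z^+$, this inverse image contains the pole, by the nilpotent orbit theorem.

Hence $Z^+$ is open, and $Z^+=Z^\circ$. ∎

### 5.2 The case of curves

**5.2.1.** We prove Theorem A (1). If there were infinitely many deformation classes, we could take $V_\nu$ in distinct classes. This contradicts 5.1.4.

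The monodromy group is constant in a family up to conjugacy. So Theorem A (2) for curves follows from this and 5.1.3.

**5.2.2.** We prove Theorem B for curves. The argument by the maximum principle is of the kind used for compact hyperbolic targets (cf. Urata [U]).

Consider the pairs of a variation $V$ as in Theorem B and an isomorphism $V_b\simeq H$. By 1.4.2 and the Schwarz lemma, there is a disc $\mathbb D_0$ around $b$ on which all their period maps are defined and take values in a fixed bounded coordinate chart of $D$.

These period maps form a relatively compact set $\mathcal I$ of vector-valued holomorphic functions on $\mathbb D_0$.

Each element of $\mathcal I$ comes from only finitely many $V$. Indeed, suppose that $V_1$ and $V_2$ give the same element. By analytic continuation, their monodromies along any loop differ by an automorphism of $H$.

The group $\mathrm{Aut}\,H$ is finite and injects into the automorphisms modulo $N\ge3$. So $V_1$ and $V_2$ agree on $X'$. There remain only finitely many possibilities on $X$.

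Suppose that $\mathcal I$ is infinite. Its set $\mathcal I'$ of accumulation points is then compact and non-empty. Let $\|\cdot\|$ be the $L^2$-norm on a smaller disc, and choose $g_\infty\in\mathcal I'$ of maximal norm. Take distinct $g_\nu\in\mathcal I$ tending to $g_\infty$, and apply 5.1.4.

We obtain a non-constant holomorphic map $p\mapsto g_p$ on the irreducible space $Z$, with $g_{p_\infty}=g_\infty$ and $g_p\in\mathcal I$ for $p\in Z^\circ$. It is nowhere locally constant, so every $g_p$ lies in $\mathcal I'$.

Hence $\|g_p\|$ attains its maximum at $p_\infty$. By the maximum principle for maps to a Hilbert space, $g_p$ is constant. This is a contradiction. ∎

**5.2.3.** Corollary C follows by taking $M$ trivial. A period map is given by a VHS with a $\Gamma$-level structure. The level structure is determined by its value at $b$, and this value has finitely many possibilities once $x$ is fixed.

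### 5.3 The general case

**5.3.1.** If Theorem A (2) or Theorem B fails, it fails along a sequence $V_\nu$. Take a very general linear section $X_1\subset X$ of dimension one, passing through $b$ in the case of Theorem B.

It is transverse to Whitney stratifications of all the divisors $S(V_\nu)\cup S(V_\mu)$. By the Lefschetz theorem for open varieties, the fundamental group of the complement of each such divisor is a quotient of that of its complement in $X_1$.

So restriction to $X_1$ preserves the monodromy groups and the irreducibility of $M/\ell M$. Moreover, $\deg S(V_\nu)=\#S(V_\nu|_{X_1})$. Theorem A (2) follows from 5.2.1.

An isomorphism $V_\nu|_{X_1}\simeq V_\mu|_{X_1}$ extends to an isomorphism of polarized local systems over $K$. It respects the Hodge structures at one point, hence everywhere, by the rigidity theorem ([Sc] (7.24)). Theorem B follows from 5.2.2. ∎

## List of notation

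| Notation | Place |
|---|---|
| $S(V)$, $\mathcal H(M)$ | §0 |
| $E^j$, $F^j$, $\vartheta$, $\omega$ | 1.1.1 |
| $\delta$ | 1.1.2 |
| $\lvert\cdot\rvert_\Lambda$, $m(a)$ | 1.2.1 |
| $\tau$, $\mathcal C$, $d$, $c_T$, $x_T$ | 1.4.1 |
| $\Omega_T$, $\mathfrak u_T$ | 1.4.4 |
| $f_T(a,k)$ | 2.2.1 |
| $\mathcal E(T',T'')$ | 2.2.2 |
| $J$ | 4.1.1 |
| $\Phi$, $\mathcal P$ | 4.3.1, 4.3.3 |
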